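# Beating e/(e−1) for Online Packet Scheduling with Deadlines

Claude

*Autonomous unpublished manuscript*

**Abstract.** In online packet scheduling, weighted unit packets with deadlines arrive over time, and one packet can be sent per step. Since 2004 the best known competitive ratio for randomized algorithms has been $e/(e-1)\approx1.582$, against a lower bound of $5/4$. We give a randomized algorithm that is $1.42$-competitive on all instances against an oblivious adversary. We also give a $4/3$-competitive algorithm for the fractional problem. From it we obtain deterministic algorithms for all instances whose ratios tend to $4/3$ as either the bandwidth or the lookahead grows.

## 1. Introduction

An instance is a finite set of packets. Packet $p$ has an integer release time $r_p$, an integer deadline $d_p\ge r_p$ and a weight $w_p>0$. It is revealed at time $r_p$ and is *live* in steps $r_p,\dots,d_p$. A live packet that has not been sent is *pending*. In each step an algorithm may send one pending packet and gain its weight. The algorithm is *$c$-competitive* if $\mathrm{OPT}\le c\cdot\mathbb E[\mathrm{ALG}]$ on every fixed instance. Thus the adversary is oblivious.

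We also consider three variants.

- With *bandwidth* $m$, up to $m$ packets may be sent per step.
- With *lookahead* $\ell$, the algorithm knows in step $t$ all packets released by step $t+\ell$.
- In the *fractional* problem, the algorithm sends amounts $x_{p,t}\ge0$ of live packets, subject to $\sum_p x_{p,t}\le1$ and $\sum_t x_{p,t}\le1$. It gains $\sum_{p,t} w_px_{p,t}$.

### Previous results

The problem was introduced by Hajek [9] and Kesselman et al. [12]. Böhm et al. [3] obtained the optimal deterministic ratio $\phi\approx1.618$ for 4-bounded instances, in which each packet is live for at most four steps. Veselý, Chrobak, Jeż and Sgall [17] then obtained $\phi$ for all instances. Three basic questions remained open; see the survey [16].

*Randomization.* The best upper bound is $e/(e-1)$, first achieved by the algorithm RMix [1, 6]; see also [11]. It is still cited as the best known bound in June 2026 [18]. The best lower bound is $5/4$ [7]. Better upper bounds were known for restricted instances, such as $5/4$ for 2-bounded instances [6] and $4/3$ for agreeable deadlines [10].

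*Bandwidth.* The best deterministic ratio for large $m$ tends to $e/(e-1)$, and $5/4$ is a lower bound for every $m$ [6].

*Lookahead.* This model was introduced in [3]. For 2-bounded instances with $\ell=1$, the optimal deterministic ratio is $(1+\sqrt{17})/4$ [3, 13]. The journal version of [3] proves a lower bound of $5/4$ for every constant $\ell$. For general instances we know of no earlier deterministic ratio below $\phi$ with any constant lookahead.

### New results

All three theorems hold for unrestricted instances.

**Theorem 1.** There is a $1.42$-competitive randomized algorithm for packet scheduling, with bandwidth one and no lookahead.

**Theorem 2.** There is a $4/3$-competitive deterministic algorithm for fractional packet scheduling.

**Theorem 3.** There are deterministic algorithms for (integral) packet scheduling with competitive ratio

- (a) $\frac43+O\big(\sqrt{\log m/m}\big)$ for bandwidth $m$ and no lookahead;
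- (b) $\frac43+O\big(\sqrt{\log \ell/\ell}\big)$ for bandwidth one and lookahead $\ell$.

| Setting | Lower bound | Previous upper bound | This paper |
|---|---|---|---|
| Randomized | 1.25 | 1.582 | **1.42** |
| Deterministic, $m\to\infty$ | 1.25 | 1.582 | **4/3** |
| Deterministic, $\ell\to\infty$ | 1.25 | 1.618 | **4/3** |

We do not determine the optimal ratios.

### Approach

For a threshold $\lambda$, consider only the packets of weight at least $\lambda$ and ignore their weights. Earliest-deadline-first solves this problem optimally online. We simulate it for all $\lambda$ at once. The simulations disagree about which packet to send, and we treat their choices as votes. A packet spends its one unit of probability mass as it receives votes, at a rate that depends on $\lambda/w_p$. The votes do not depend on the algorithm's random choices, which is how we exploit the obliviousness of the adversary.

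Several ingredients have precedents.

- The probabilities in Section 3 resemble those of Jeż [11], applied to simulated weights and passed through a nonlinear function.
- Discarding items to preserve negative dependence is a device from online rounding; see, for example, [4]. The property we maintain is called submodular dominance in [14].
- Section 4 splits the gain into prices and utilities, as in primal–dual analyses of online matching [5]. Accounting by weight levels also appears in edge-weighted matching [8].
- The bundles in Section 5 follow Shmoys and Tardos [15].

## 2. Preliminaries

Order the packets by deadline, breaking ties by order of arrival, and call this order $\prec$. The algorithm EDF always sends the $\prec$-first pending packets. We use three standard facts.

- **(F1)** A schedule is a bipartite matching of packets to steps. Hence, for any integer capacities of the steps, the fractional and integral offline optima coincide.
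- **(F2)** For any integer capacities of the steps, EDF sends the maximum possible number of packets.
- **(F3)** The sets of packets that can be scheduled together are the independent sets of a transversal matroid.

For $\lambda>0$, let $N(\lambda)$ be the maximum number of packets of weight at least $\lambda$ that can be scheduled together. Writing each weight as $\int_0^\infty \mathbf 1[w_p\ge\lambda]\,d\lambda$ gives

$$\mathrm{OPT}\le\int_0^\infty N(\lambda)\,d\lambda. \tag{1}$$

We write $x^+=\max\{x,0\}$.

## 3. The randomized algorithm

### 3.1 Residual weights

Each packet has a *residual* $\rho_p$, initially $w_p$. Residuals evolve deterministically, regardless of which packets the algorithm sends.

In step $t$, list all live packets in the order $\prec$, including those already sent. A packet is a *record* if its residual is positive and strictly exceeds all earlier residuals in the list. Let the records be $p_1\prec\dots\prec p_k$, with residuals $u_1<\dots<u_k$. Put $u_0=0$ and $U_t=u_k$. At the end of the step, lower the residual of each $p_i$ from $u_i$ to $u_{i-1}$.

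**Lemma 4.** $\mathrm{OPT}\le\sum_tU_t$.

*Proof.* Fix $\lambda>0$ and consider the set of live packets with residual at least $\lambda$. A packet enters this set on release exactly when $w_p\ge\lambda$.

The set is nonempty in step $t$ exactly when $U_t\ge\lambda$. In that case its $\prec$-first element is the record $p_i$ with $u_{i-1}<\lambda\le u_i$. The update of residuals removes this element from the set and no other.

The set is therefore the set of pending packets of EDF run on the packets of weight at least $\lambda$. By (F2), $N(\lambda)=|\{t:U_t\ge\lambda\}|$. Integrate over $\lambda$ and apply (1). ∎

We will gain at least $U_t/1.42$ in expectation in every step $t$.

### 3.2 The algorithm

Let $g=0.84$, and let $K>g$ be the solution of

$$2g-K+K\ln(K/g)=1. \tag{2}$$

The left side increases for $K>g$. It equals $0.9997\ldots$ at $K=1.409$ and $1.0001\ldots$ at $K=1.4098$. Hence $1.409<K<1.4098$, and $2/K<1.42$.

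For $z\in[0,1]$ define

$$\kappa(z)=\max\Big\{g,\frac K{2-z}\Big\},\qquad a(z)=\int_0^z\kappa(\zeta)\,d\zeta .$$

**Lemma 5.** We have $a(1)=1$. For all $z\in[0,1]$, we have $a(z)\ge gz$ and $z\kappa(z)\le Ka(z)$.

*Proof.* The two branches of $\kappa$ meet at $z_*=2-K/g\in(0,1)$. So $a(1)=gz_*+K\ln(2-z_*)=1$ by (2). The bound $a(z)\ge gz$ is immediate.

On $[0,z_*]$ the last inequality holds because $K\ge1$. On $[z_*,1]$ it says that $a(z)-z/(2-z)\ge0$. This function is nonnegative at $z_*$ and zero at $1$. Its derivative is $(K(2-z)-2)/(2-z)^2$, which can change sign only from positive to negative. So the function is nonnegative on the whole interval. ∎

The algorithm sometimes discards packets. Call a packet *available* if it has been neither sent nor discarded.

**Step $t$.**

1. Compute the records $p_1,\dots,p_k$. Write $w_i$ for the true weight of $p_i$, and set
$$h_i=1-\frac{a(u_{i-1}/w_i)}{a(u_i/w_i)}\in(0,1].$$
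2. Go through the available records in order of decreasing true weight. Set $y_i$ to the minimum of $h_i$ and one minus the sum of the $y$-values already assigned.
3. Send at most one available record, choosing $p_i$ with probability $y_i$.
4. Discard each other available record $p_i$ independently with probability $(h_i-y_i)/(1-y_i)$, read as $0$ if $y_i=1$.
5. Update the residuals.

An available record $p_i$ becomes unavailable with probability exactly $h_i$, whichever other packets are available. By telescoping, each packet $p$ is available with probability $a(\rho_p/w_p)$ at the start of every step.

For intuition, suppose that the records are closely spaced and still have their original weights. The choice $a(z)=z$ would spread the step over the weights in $[U_t/e,U_t]$, as RMix does. Our function has slope $K$ at $z=1$, so it spreads the step over roughly $[U_t/2,U_t]$. In exchange, packets with small residuals are available less often. We can afford this because they are worth much more than their residuals.

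### 3.3 Reduction to independent availability

Fix the instance. Let $A_t$ be the set of packets available at the start of step $t$, including unreleased and expired ones. Let $B_t$ contain each packet $p$ *independently* with probability $a(\rho_p/w_p)$, where $\rho_p$ is its residual at the start of step $t$.

**Lemma 6.** $\mathbb E F(A_t)\ge\mathbb E F(B_t)$ for every submodular set function $F$.

*Proof.* We use induction on $t$. Initially both sets contain all packets.

Let $T$ contain each record $p_i$ of step $t$ independently with probability $h_i$. Put $\tilde F(S)=\mathbb E F(S\setminus T)$. Then $\tilde F$ is submodular and $\mathbb E\tilde F(B_t)=\mathbb EF(B_{t+1})$. By the induction hypothesis applied to $\tilde F$, it suffices to show that

$$\mathbb E[F(A_{t+1})\mid A_t=S]\ge\tilde F(S).$$

Condition on $A_t=S$. Flip the discard coins of all available records in advance, and let $D$ be the set they select. Let $Y$ be the set of packets sent, so $|Y|\le1$. Then $Y$ is independent of $D$, and $A_{t+1}=S\setminus(D\cup Y)$.

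Let $Y'$ contain each available record $p_i$ with probability $y_i$, independently of each other and of $D$. Then $D\cup Y'$ has the same distribution as $T\cap S$.

For fixed $D$, the function $H(Z)=F(S\setminus(D\cup Z))$ is submodular. Hence

$$H(Z)\le H(\emptyset)+\sum_{p\in Z}\big(H(\{p\})-H(\emptyset)\big),$$

with equality when $|Z|\le1$. Since $Y$ and $Y'$ have the same marginals, $\mathbb EH(Y)\ge\mathbb EH(Y')$. Averaging over $D$ finishes the proof. ∎

Given $A_t=S$, the expected gain in step $t$ is the value of a fractional knapsack problem:

$$G(S)=\max\Big\{\sum_iw_iy_i:\ 0\le y_i\le h_i\mathbf 1[p_i\in S],\ \sum_iy_i\le1\Big\}.$$

Equivalently,

$$G(S)=\int_0^\infty\min\Big\{1,\sum_{i:\,p_i\in S,\ w_i\ge v}h_i\Big\}\,dv .$$

This formula shows that $G$ is submodular. By Lemma 6, the expected gain in step $t$ is at least $\mathbb EG(B_t)$.

### 3.4 The gain in one step

Let $W$ solve $W(0)=0$ and $W'=\min\{g,\,1-W/K\}$. Explicitly, with $R_1=K(1-g)/g$,

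$$W(R)=\begin{cases}gR,&0\le R\le R_1,\\ K\big(1-g\,e^{-(R-R_1)/K}\big),&R\ge R_1.\end{cases}$$

The function $W$ is increasing and satisfies $W(R)\le gR$. It reaches $K/2$ at

$$R^*=K\Big(\frac{1-g}{g}+\ln(2g)\Big)<1.4098\cdot0.7093<1 .$$

**Lemma 7.** Let $0\le z'<z\le1$ and $0\le R\le R^*$. Put $\alpha=a(z)$, $h=1-a(z')/\alpha$ and $y=\min\{h,R\}$. Then

$$\alpha\big(y+z'W(R-y)\big)+(1-\alpha)z'W(R)\ \ge\ zW(R).$$

*Proof.* The claim is equivalent to

$$\alpha y-\alpha z'\big(W(R)-W(R-y)\big)\ \ge\ (z-z')W(R). \tag{3}$$

*Case $h\ge R$.* The left side of (3) is

$$\alpha R-\alpha z'W(R)\ \ge\ gzR-z'W(R)\ \ge\ (z-z')W(R).$$

*Case $h<R$.* Now $h<1$, so $z'>0$. Put $s=1-W(R)/K$, and note that $s\in[\frac12,1]$.

The logarithmic derivative of $1-W/K$ is at least $-1/K$. Hence, for $0\le\tau\le R$,

$$W'(R-\tau)\le1-W(R-\tau)/K\le s\,e^{\tau/K}.$$

For $\zeta\in[z',z]$ let $\tau(\zeta)=(a(\zeta)-a(z'))/\alpha$. This function increases from $0$ to $h$. Lemma 5 gives $(\ln a)'(\zeta)\le K/\zeta$, and so

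$$\tau(\zeta)\le1-\frac{a(z')}{a(\zeta)}\le\ln\frac{a(\zeta)}{a(z')}\le K\ln\frac{\zeta}{z'} .$$

The last two displays give $z'W'(R-\tau(\zeta))\le s\zeta$. By a change of variables, the left side of (3) equals

$$\int_{z'}^z\kappa(\zeta)\big(1-z'W'(R-\tau(\zeta))\big)\,d\zeta\ \ge\ \int_{z'}^z\frac{K(1-s\zeta)}{2-\zeta}\,d\zeta .$$

Finally,

$$(1-s\zeta)-(1-s)(2-\zeta)=(2s-1)(1-\zeta)\ge0 .$$

So the last integrand is at least $K(1-s)=W(R)$, which proves (3). ∎

**Proof of Theorem 1.** Fix a step $t$. Let $G_i(R)$ be the expected value of the knapsack problem for $B_t$ when the capacity is $R$ and only $p_1,\dots,p_i$ may be used. We show by induction on $i$ that

$$G_i(R)\ge u_iW(R)\qquad\text{for all }R\in[0,R^*].$$

The case $i=0$ is trivial. For $i\ge1$, put $z=u_i/w_i$, $z'=u_{i-1}/w_i$, $\alpha=a(z)$ and $y=\min\{h_i,R\}$.

The packet $p_i$ belongs to $B_t$ with probability $\alpha$, independently of the other packets. When it does, take the amount $y$ of it. In either case, use the remaining capacity optimally on $p_1,\dots,p_{i-1}$. The induction hypothesis and Lemma 7 give

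$$\begin{aligned}G_i(R)&\ge\alpha\big(w_iy+G_{i-1}(R-y)\big)+(1-\alpha)G_{i-1}(R)\\&\ge w_i\Big[\alpha\big(y+z'W(R-y)\big)+(1-\alpha)z'W(R)\Big]\\&\ge u_iW(R).\end{aligned}$$

Since $R^*<1$, the expected gain in step $t$ is at least

$$\mathbb EG(B_t)=G_k(1)\ge G_k(R^*)\ge \tfrac K2\,U_t.$$

Summing over $t$ and applying Lemma 4 gives $\mathrm{OPT}\le\frac2K\,\mathbb E[\mathrm{ALG}]\le1.42\,\mathbb E[\mathrm{ALG}]$. ∎

The algorithm uses only the relative order of the deadlines and the knowledge of which packets are live. Theorem 1 therefore also holds for the more general problem of collecting weighted items from a dynamic queue [2].

## 4. The fractional algorithm

We now use the actual deadlines. They let each simulation reject packets on arrival, so that every admitted packet is eventually sent. A packet can then compensate for a poor return on some votes with a better return on others.

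### 4.1 Admission at every threshold

For each $\lambda>0$, process the packets of weight at least $\lambda$ in order of arrival, with one fixed order for simultaneous arrivals. *Admit* a packet at level $\lambda$ if it can be scheduled together with all packets admitted earlier at this level, using their original release times and deadlines. Run EDF on the admitted packets.

By (F3), exactly $N(\lambda)$ packets are admitted. By (F2), EDF sends all of them.

A packet $p$ is rejected at a level $\lambda\le w_p$ exactly when it lies in the matroid span of the earlier packets of weight at least $\lambda$. This span shrinks as $\lambda$ grows. So the levels that admit $p$ form an interval $(b_pw_p,\,w_p]$, where $b_p\in[0,1]$ is known when $p$ arrives. By (1),

$$\mathrm{OPT}\le\sum_p(1-b_p)w_p. \tag{4}$$

Let $I_{p,t}$ be the set of levels at which EDF sends $p$ in step $t$. These sets have two properties.

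- For fixed $t$, they are pairwise disjoint.
- For fixed $p$, they partition $(b_pw_p,w_p]$.

Levels between two consecutive packet weights behave identically. So each $I_{p,t}$ is a finite union of intervals and can be computed in step $t$.

### 4.2 Spending rates

For $\xi\ge0$ define

$$\psi(\xi)=\max\big\{0,\ \min\{0.9,\ 0.7\xi-0.35\},\ \min\{0.75,\ 4.7\xi-3.95\}\big\}.$$

**Lemma 8.** We have $\int_0^\infty\psi(\xi)\xi^{-2}\,d\xi\le1$. Moreover, for every $b\in[0,1]$ there are functions $f,v:(0,1]\to[0,\infty)$ such that

$$f(z)(1-\xi z)^++\psi(\xi)\ge v(z)\qquad\text{for all }z\in(0,1],\ \xi\ge0, \tag{5}$$

and

$$\int_b^1f\le1,\qquad\int_b^1v\ge\tfrac34(1-b). \tag{6}$$

*Proof.* We construct two pairs satisfying (5) and interpolate between them.

*The first pair.* Let

$$f_0(z)=\min\Big\{\frac{0.9}{1-z/2},\ \frac{0.7}z\Big\},\qquad v_0(z)=\Big(1-\frac z2\Big)f_0(z)=\min\Big\{0.9,\ \frac{0.7}z-0.35\Big\}.$$

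Both minima switch branches at $z=0.56$.

If $\psi(\xi)\ge0.9$, then (5) is immediate. Otherwise $\psi(\xi)\ge0.7(\xi-\frac12)^+$. Since $0\le zf_0(z)\le0.7$, we get

$$f_0(z)(1-\xi z)=v_0(z)-zf_0(z)\big(\xi-\tfrac12\big)\ge v_0(z)-\psi(\xi).$$

*The second pair.* For $z\le7/11$ let $(f_1,v_1)=(f_0,v_0)$. For $z>7/11$ let

$$f_1(z)=\frac{0.47}{1-0.9z},\qquad v_1(z)=0.75 .$$

Thus $v_1=\max\{v_0,0.75\}$.

We check (5) for $z>7/11$. If $\xi\ge1$, then $\psi(\xi)\ge0.75$. On $[0,1]$ we have

$$\psi(\xi)=0.7(\xi-0.5)^++4(\xi-0.9)^+.$$

This function is convex. At $\xi=0.9$ it has value $0.28$ and one-sided slopes $0.7$ and $4.7$. Since $zf_1(z)\in[0.7,4.7]$, for $\xi\in[0,1]$ we obtain

$$\psi(\xi)\ge0.28+zf_1(z)(\xi-0.9)=0.75-f_1(z)(1-\xi z).$$

*Integrals.* Direct integration over $(0,1]$ gives

$$\begin{aligned}
\textstyle\int f_0&=1.8\ln\tfrac{25}{18}+0.7\ln\tfrac{25}{14}=0.9971\ldots<1,\\
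\textstyle\int v_0&=0.35+0.7\ln\tfrac{25}{14}=0.7558\ldots>0.75,\\
\textstyle\int(f_1-f_0)&=\tfrac{47}{90}\ln\tfrac{47}{11}-0.7\ln\tfrac{11}7=0.4420\ldots<0.45,\\
\textstyle\int(v_1-v_0)&=0.4-0.7\ln\tfrac{11}7=0.0836\ldots>0.075 .
\end{aligned}$$

For $\xi\ge1$ we have $\psi(\xi)=v_1(1/\xi)$. Therefore

$$\int_0^\infty\frac{\psi(\xi)}{\xi^2}\,d\xi=0.7\big(\ln2-\tfrac12\big)+4\big(\ln\tfrac{10}9-\tfrac1{10}\big)+\int_0^1v_1=0.9961\ldots<1 .$$

*Interpolation.* Let $\theta=\min\{1,2b\}$ and $(f,v)=(1-\theta)(f_0,v_0)+\theta(f_1,v_1)$. Condition (5) is preserved by convex combinations.

Suppose $b\le\frac12$. On $(0,b]$ we have $f\ge0.9$ and $v=0.9$. Hence

$$\int_b^1f\le1+2b\cdot0.45-0.9b=1,\qquad\int_b^1v\ge0.75+2b\cdot0.075-0.9b=\tfrac34(1-b).$$

Suppose $b>\frac12$. Then $\int_b^1f\le\int_{1/2}^1f_1\le1$ by the case $b=\frac12$, and $v=v_1\ge\frac34$ everywhere. ∎

### 4.3 The algorithm and its analysis

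When $p$ arrives, let $(f_p,v_p)$ be the pair from Lemma 8 for $b=b_p$. In step $t$, packet $p$ *offers* the amount

$$o_{p,t}=\frac1{w_p}\int_{I_{p,t}}f_p(\lambda/w_p)\,d\lambda .$$

The algorithm accepts offers in order of decreasing weight until the unit capacity is used up. The last accepted offer may be accepted only in part.

Only live packets make offers, and $\sum_to_{p,t}=\int_{b_p}^1f_p\le1$. So the resulting fractional schedule is feasible.

**Proof of Theorem 2.** Fix a step $t$. If the offers total less than one, put $q=0$. Otherwise let $q$ be the weight of the packet at which the capacity is exhausted. In both cases the gain in this step is

$$q+\sum_po_{p,t}(w_p-q)^+ .$$

We have $q\ge\int_0^\infty\psi(q/\lambda)\,d\lambda$. For $q>0$ this follows from Lemma 8 by substituting $\xi=q/\lambda$, and for $q=0$ both sides vanish.

The sets $I_{p,t}$ are disjoint and $\psi\ge0$. So the gain is at least

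$$\sum_p\int_{I_{p,t}}\Big[\psi\Big(\frac q\lambda\Big)+f_p\Big(\frac\lambda{w_p}\Big)\Big(1-\frac q{w_p}\Big)^+\Big]d\lambda\ \ge\ \sum_p\int_{I_{p,t}}v_p\Big(\frac\lambda{w_p}\Big)d\lambda ,$$

where we used (5) with $z=\lambda/w_p$ and $\xi=q/\lambda$.

Sum over $t$ and apply (6) and (4). The total gain is at least

$$\sum_pw_p\int_{b_p}^1v_p\ \ge\ \tfrac34\sum_p(1-b_p)w_p\ \ge\ \tfrac34\,\mathrm{OPT}.\qquad∎$$

## 5. Deterministic algorithms

We now round the fractional algorithm, using it as a black box.

Fix $\varepsilon\in(0,1)$. Round every weight down to a power $\omega_i=(1+\varepsilon)^i$ with $i\in\mathbb Z$, and call $i$ the packet's *class*. This costs a factor of $1+\varepsilon$ in the ratio. From now on all gains refer to the rounded weights.

Let $L=1+\lceil2\ln(1/\varepsilon)/\ln(1+\varepsilon)\rceil$. Then, for every $i$,

$$\sum_{j\le i-L}\omega_j=\frac{(1+\varepsilon)^{1-L}}{\varepsilon}\,\omega_i\le\varepsilon\,\omega_i. \tag{7}$$

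Both algorithms choose integer *quotas* $c_{i,t}\ge 0$. In step $t$ they send the $c_{i,t}$ earliest-deadline pending packets of class $i$, or all of them if there are fewer. Applying (F1) and (F2) to each class, with the quotas actually chosen, gives the following.

**Lemma 9.** Let $x'\ge0$ be supported on pairs $(p,t)$ with $p$ live in step $t$. Suppose that $\sum_tx'_{p,t}\le1$ for every $p$, and that $\sum_{p\text{ in class }i}x'_{p,t}\le c_{i,t}$ for every $i$ and $t$. Then $\mathrm{ALG}\ge\sum_{p,t} w_px'_{p,t}$.

Let $i_t$ be the heaviest class in which the integral algorithm has a pending packet in step $t$. If there is none, put $i_t=-\infty$ and $\omega_{i_t}=0$. Quotas given in step $t$ to classes above $i_t$ use no bandwidth, but they still count in Lemma 9.

### 5.1 Bandwidth: proof of Theorem 3(a)

Assume $m>L$. Split each step into $m$ substeps, and make each packet live in all substeps of the steps in which it was live. This gives a bandwidth-one instance with the same optimum.

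Run the fractional algorithm on this instance, and let $\mathrm{FRAC}$ be its gain. Let $X_{i,t}$ be the amount of class $i$ that it sends during step $t$. These amounts can be computed at the start of step $t$, and $\sum_iX_{i,t}\le m$.

With $\beta=1-L/m$, set

$$c_{i,t}=\lfloor\beta X_{i,t}\rfloor+\mathbf 1[i>i_t-L].$$

Classes above $i_t$ send nothing, so at most $\beta m+L=m$ packets are sent. A packet of class $i_t$ is sent whenever any packet is pending, so $\sum_t\omega_{i_t}\le\mathrm{ALG}$.

Scale the fractional schedule down so that class $i$ has total amount $\min\{c_{i,t},\beta X_{i,t}\}$ in step $t$. This equals $\beta X_{i,t}$ if $i>i_t-L$, and is at least $\beta X_{i,t}-1$ otherwise. Lemma 9 and (7) give

$$\mathrm{ALG}\ge\beta\,\mathrm{FRAC}-\varepsilon\sum_t\omega_{i_t}\ge\beta\,\mathrm{FRAC}-\varepsilon\,\mathrm{ALG}.$$

The ratio for the original weights is thus at most $\frac43(1+\varepsilon)^2/(1-L/m)$.

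Take $\varepsilon=\sqrt{\ln m/m}$, so that $L=O(\sqrt{m\log m})$. This proves the bound for large $m$. For bounded $m$, use the 2-competitive greedy algorithm [12]. ∎

### 5.2 Lookahead: proof of Theorem 3(b)

Let $x$ be the schedule of the fractional algorithm and $\mathrm{FRAC}$ its gain. In step $t$ we can compute $x$ up to step $t+\ell$. Put $n=\lfloor\ell/(8L)\rfloor$ and assume $n\ge2$.

**Blocks and zones.** We divide time into rounds. In a round starting at step $s$, consider the $2n$ consecutive intervals of $4L$ steps that begin at $s$. The last $n$ of them are the *candidates*.

The round's *zone* is a candidate in which $x$ gains least. Its *block* consists of the steps from $s$ until just before the zone. The next round starts immediately after the zone.

The next round starts after step $s+4Ln$, so its candidates start after step $s+8Ln$. Candidates of different rounds are therefore disjoint. It follows that $x$ gains at most $\mathrm{FRAC}/n$ in all zones together.

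**Quotas in a zone.** Let $t$ be the first step of a zone. Every class above $i_t$ gets quota $4$ in step $t$.

If $i_t$ is finite, each of the $L$ classes $i_t,i_t-1,\dots,i_t-L+1$ gets four steps of the zone to itself, with quota $1$ in each. Step $t$ goes to class $i_t$. All other quotas in the zone are zero.

At most one packet is sent per step, and the algorithm gains at least $\omega_{i_t}$ in the zone.

**Quotas in a block.** Consider the packets of which $x$ sends a positive amount in a block $B$. Such a packet is

- *left* if there is a preceding zone and the packet is live throughout it;
- *right* if it is not left and is live throughout the following zone;
- *inner* otherwise.

A packet sent partly in two different blocks is live throughout the zones between them. So $x$ sends an inner packet of $B$ in no other block.

For each class, arrange the mass of its left packets sent in $B$ in order of sending time. Cut this mass into consecutive *bundles* of mass one, except that the earliest bundle may be smaller. *Export* the two earliest bundles to the preceding zone, or all bundles if there are fewer than two.

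Turn each remaining bundle into a unit job with the weight of its class. The job's window runs from the start of $B$ to the first step in which any of the bundle's mass is sent. Every packet in the bundle is live throughout this window.

Treat the right packets symmetrically. The latest bundle may be smaller, and the two latest bundles are exported to the following zone. Each remaining bundle becomes a job whose window runs from its last sending step to the end of $B$.

Finally, each inner packet is a job, with its window restricted to $B$.

At the start of $B$, compute a maximum-weight integral schedule of these jobs. In each step that this schedule uses, give quota $1$ to the class of the scheduled job. All other quotas in $B$ are zero.

**The job schedule loses only exported mass.** We exhibit a fractional schedule of the jobs.

- Send the inner packets as $x$ does.
- Place each left job in the capacity that $x$ uses for the preceding left bundle of its class.
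- Place each right job in the capacity that $x$ uses for the following right bundle of its class.

Because two bundles were exported, these neighbouring bundles have mass exactly one. Their steps lie in the job's window, and no capacity is used twice. By (F1), the integral job schedule has weight at least the gain of $x$ in $B$ minus the weight of the exported mass.

**Applying Lemma 9.** Define $x'$ as follows.

- A scheduled inner packet is sent entirely in its assigned step.
- The mass of a scheduled bundle is sent in the step assigned to its job.
- A zone with first step $t$ receives at most four exported bundles of each class, and all their packets are live throughout the zone. For classes $i>i_t-L$, send these bundles within the zone's quotas. Drop the others, whose total weight is at most $4\varepsilon\omega_{i_t}$ by (7).

An inner packet is used at most once. Every other packet is used at most to the extent that $x$ uses it. So $x'$ satisfies the conditions of Lemma 9.

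The algorithm gains at least $\omega_{i_t}$ in the zone starting at $t$, so the dropped bundles have total weight at most $4\varepsilon\,\mathrm{ALG}$. Hence

$$\mathrm{ALG}\ge(1-1/n)\,\mathrm{FRAC}-4\varepsilon\,\mathrm{ALG}.$$

The ratio for the original weights is at most $\frac43(1+\varepsilon)(1+4\varepsilon)/(1-1/n)$.

Take $\varepsilon=\sqrt{\ln\ell/\ell}$, so that $1/n=O(\sqrt{\log\ell/\ell})$. This proves the bound for large $\ell$. For bounded $\ell$, use the greedy algorithm. ∎

## 6. Open problems

The optimal randomized ratio against an oblivious adversary now lies in $[1.25,1.42]$. Our proof needs the instance to be fixed in advance, so it does not improve the bound $e/(e-1)$ against adaptive adversaries.

The reductions in Section 5 apply to any deterministic fractional algorithm. A $5/4$-competitive fractional algorithm would therefore determine the optimal ratio in the limit of both large bandwidth and large lookahead.

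## References

1. Y. Bartal, F. Chin, M. Chrobak, S. Fung, W. Jawor, R. Lavi, J. Sgall, T. Tichý. Online competitive algorithms for maximizing weighted throughput of unit jobs. STACS 2004.
2. M. Bienkowski, M. Chrobak, C. Dürr, M. Hurand, A. Jeż, Ł. Jeż, G. Stachowiak. Collecting weighted items from a dynamic queue. SODA 2009; *Algorithmica*, 2013.
3. M. Böhm, M. Chrobak, Ł. Jeż, F. Li, J. Sgall, P. Veselý. Online packet scheduling with bounded delay and lookahead. ISAAC 2016; *Theoretical Computer Science*, 2019. arXiv:1606.09395.
4. M. Braverman, M. Derakhshan, T. Pollner, A. Saberi, D. Wajc. New philosopher inequalities for online Bayesian matching, via pivotal sampling. SODA 2025.
5. N. Buchbinder, K. Jain, J. Naor. Online primal-dual algorithms for maximizing ad-auctions revenue. ESA 2007.
6. F. Chin, M. Chrobak, S. Fung, W. Jawor, J. Sgall, T. Tichý. Online competitive algorithms for maximizing weighted throughput of unit jobs. *Journal of Discrete Algorithms* 4(2):255–276, 2006.
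7. F. Chin, S. Fung. Online scheduling with partial job values: does timesharing or randomization help? *Algorithmica*, 2003.
8. M. Fahrbach, Z. Huang, R. Tao, M. Zadimoghaddam. Edge-weighted online bipartite matching. FOCS 2020.
9. B. Hajek. On the competitiveness of on-line scheduling of unit-length packets with hard deadlines in slotted time. CISS 2001.
10. Ł. Jeż. A 4/3-competitive randomized algorithm for online scheduling of packets with agreeable deadlines. arXiv:0905.4068.
11. Ł. Jeż. One to rule them all: a general randomized algorithm for buffer management with bounded delay. arXiv:1102.1273.
12. A. Kesselman, Z. Lotker, Y. Mansour, B. Patt-Shamir, B. Schieber, M. Sviridenko. Buffer overflow management in QoS switches. *SIAM Journal on Computing* 33(3):563–583, 2004.
13. K. M. Kobayashi. An optimal algorithm for 2-bounded delay buffer management with lookahead. arXiv:1807.00121.
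14. F. Qiu, S. Singla. Submodular dominance and applications. APPROX 2022.
15. D. Shmoys, É. Tardos. An approximation algorithm for the generalized assignment problem. *Mathematical Programming*, 1993.
16. P. Veselý. Packet scheduling: plans, monotonicity, and the golden ratio. *SIGACT News*, 2021.
17. P. Veselý, M. Chrobak, Ł. Jeż, J. Sgall. A φ-competitive algorithm for scheduling packets with deadlines. SODA 2019; *SIAM Journal on Computing*, 2022. arXiv:1807.07177.
18. Online packet scheduling with deadlines and learning. arXiv:2606.00835, 2026.
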